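\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Spin}{\mathrm{Spin}(7)}
\newcommand{\Ahat}{\widehat{A}}
\newcommand{\I}{\sqrt{-1}}
\newcommand{\cyl}{\mathrm{cyl}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{A Bott manifold with holonomy $\Spin$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bfseries Abstract.}
We construct a compact simply-connected $8$-manifold with holonomy $\Spin$ and signature zero. Thus the Bott class in the spin bordism group $\Omega_8^{\mathrm{Spin}}$ has a simply-connected Ricci-flat representative. The same construction gives compact $\Spin$-manifolds of negative signature, and others whose Euler characteristic is zero or negative. The ingredients are a K3 surface and a rational elliptic surface, each with an action of $\Z_2\times\Z_2$. From these we form two asymptotically cylindrical Calabi--Yau fourfolds and divide each by a free antiholomorphic involution. We join the quotients by a map which preserves the Cayley form but rotates the complex structure. The example of signature zero comes from a real plane sextic with eight ovals, and has Betti numbers $(b^2,b^3,b^4)=(12,72,70)$.

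\section{Introduction}

This paper answers the question of whether holonomy $\Spin$ forces the signature or the Euler characteristic of a compact $8$-manifold to be positive. By a \emph{compact $\Spin$-manifold} we mean a compact Riemannian $8$-manifold $M$ whose holonomy group is exactly $\Spin$. Such a manifold is simply-connected and has $\Ahat(M)=1$. Its signature $\tau(M)$ and Euler characteristic $\chi(M)$ are related by
\[
\chi(M)=3\tau(M)-48 .
\]
The first examples are due to Joyce, who resolved quotients of flat tori \cite{J96} and quotients of Calabi--Yau orbifolds by antiholomorphic involutions \cite{J99}. Further ones were found by Clancy \cite{Cl} and by Doi and Yotsutani \cite{DY}. The examples listed in \cite{J00,Cl,DY} have $\chi>0$, and hence $\tau>16$, and we know of no exception in the literature. For Calabi--Yau fourfolds, negative Euler characteristics have long been known \cite{KLRY}. The sign is also of interest in M-theory, where $\chi/24$ has to be cancelled by branes and fluxes \cite{SVW}.

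The value $\tau=0$ has a particular meaning. The pair $(\Ahat,\tau)$ identifies $\Omega_8^{\mathrm{Spin}}$ with $\Z^2$ \cite{Mi}. The generator $(0,1)$ is represented by $\mathbb{H}P^2$. We call the other generator $(1,0)$ the \emph{Bott class}, and a simply-connected representative of it a \emph{Bott manifold}. (Some authors ask only for $\Ahat=1$.) By the Lichnerowicz formula, a metric of nonnegative scalar curvature on a Bott manifold has a parallel spinor, and its holonomy must then be $\Spin$; compare \cite{Fu}. So some Bott manifold has nonnegative scalar curvature if and only if there is a compact $\Spin$-manifold of signature zero.

We shall prove in Theorem \ref{thm:examples} that for each $p=1,\dots,10$ there is a compact $\Spin$-manifold $M_p$ with
\[
(b^2,b^3,b^4)=(12,\;40+4p,\;102-4p),\qquad \tau=32-4p,\qquad \chi=48-12p .
\]
Thus \emph{$M_8$ is a Ricci-flat Bott manifold}. The manifolds $M_9$ and $M_{10}$ have negative signature, and $M_4$ has Euler characteristic zero.

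Let us describe the construction. Put $\Gamma=\{1,\gamma_1,\gamma_2,\gamma_3\}\cong\Z_2\times\Z_2$. We take a hyperk\"ahler K3 surface $K$ with an isometric action of $\Gamma$, such that $\gamma_i$ is holomorphic for the $i$-th complex structure and antiholomorphic for the other two. We also take the complement $R^\circ$ of a smooth fibre in a rational elliptic surface, on which $\gamma_1$ acts holomorphically while $\gamma_2$ and $\gamma_3$ act antiholomorphically and freely. The crepant resolution $X$ of $(K\times R^\circ)/\gen{\gamma_1}$ is a noncompact version of the Calabi--Yau manifolds of Borcea \cite{Bo} and Voisin \cite{Vo}. It has an asymptotically cylindrical Ricci-flat metric by a theorem of Haskins, Hein and Nordstr\"om \cite{HHN}. The quotient $X/\gen{\gamma_2}$ is smooth, with cross-section $(K\times T^3)/\Gamma$. On this cross-section $\gamma_1$ and $\gamma_2$ play symmetric roles, so we can attach a second piece in which they are exchanged.

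The Euler characteristic of the result involves the product of the Euler characteristics of the fixed curves in $K$ and in $R^\circ$. We make it negative by choosing curves of large genus in $K$ and rational curves in $R^\circ$.

Several of these ideas come from earlier work. Rotating the complex structure across a neck is the principle of Kovalev's twisted connected sum for $G_2$ \cite{K03}. Antiholomorphic quotients, and the use of two complex structures compatible with one Cayley form to kill the fundamental group, appear in Joyce's second construction \cite{J99}. Kovalev \cite{K13} took such quotients of asymptotically cylindrical Calabi--Yau orbifolds, and Doi and Yotsutani \cite{DY} glued two of them with matching complex structures. We follow \cite{DY} in applying Joyce's existence theorem to a long neck. Another connected sum, in which one piece comes from a $G_2$-manifold, was proposed by Braun and Sch\"afer-Nameki \cite{BS}. Topologically, our manifolds are resolutions of $(\mathrm{K3}\times\mathrm{K3})/\Gamma$ along a set of codimension four. Singularities of this kind are resolved analytically in \cite{JK} for $G_2$; see \cite{Ba} for a recent $\Spin$ example. We do not need that analysis, because both of our pieces are smooth.

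Section \ref{sec:structures} collects the facts on $\Spin$-structures that we use. In Section \ref{sec:gluing} we build the pieces, glue them and compute the topology of the result, which leads to Theorem \ref{thm:gluing}. In Section \ref{sec:examples} we apply this theorem to double planes branched over real sextics. Section \ref{sec:other} contains a second family and a table.

\section{$\Spin$-structures and hyperk\"ahler triples}\label{sec:structures}

Our reference for this section is \cite{J00}, Chapters 10 and 13.

A \emph{$\Spin$-structure} on an oriented $8$-manifold is a $4$-form $\Phi$ which at each point is equivalent to the standard Cayley form on $\R^8$ by an oriented linear isomorphism. It determines a metric $g_\Phi$. If $d\Phi=0$, then $\Phi$ is called \emph{torsion-free}, and the holonomy group of $g_\Phi$ lies in $\Spin$. There is a smooth pointwise retraction $\Pi$ from a neighbourhood of the Cayley forms in $\Lambda^4$ onto the Cayley forms.

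A \emph{Calabi--Yau structure} on a complex fourfold consists of a K\"ahler form $\varpi$ and a holomorphic volume form $\Omega$ such that
\begin{equation}\label{eq:CY}
\frac{\varpi^4}{4!}=\frac{1}{16}\,\Omega\wedge\overline{\Omega}.
\end{equation}
In this case $\frac12\varpi^2+\operatorname{Re}\Omega$ is a torsion-free $\Spin$-structure for the complex orientation.

\begin{theorem}[Joyce \cite{J00}, Theorem 13.6.1]\label{thm:exist}
Given $\lambda,\mu,\nu>0$, there is $\epsilon_*>0$ with the following property. Let $0<\epsilon<\epsilon_*$. Let $\Phi$ be a $\Spin$-structure on a compact $8$-manifold $M$, and let $\phi$ be a $4$-form with $d\Phi+d\phi=0$. Assume that
\[
\|\phi\|_{L^2}\leqslant\lambda\epsilon^{13/3},\qquad \|d\phi\|_{L^{10}}\leqslant\lambda\epsilon^{7/5},
\]
and that $g_\Phi$ has injectivity radius at least $\mu\epsilon$ and curvature bounded by $\nu\epsilon^{-2}$. Then $M$ has a torsion-free $\Spin$-structure inducing the same orientation.
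\end{theorem}

\begin{theorem}[Joyce \cite{J00}, Theorem 10.6.1]\label{thm:Ahat}
A compact $8$-manifold $M$ with a torsion-free $\Spin$-structure satisfies $48\Ahat(M)=3\tau(M)-\chi(M)$. If $M$ is simply-connected and $\Ahat(M)=1$, then its holonomy group is $\Spin$.
\end{theorem}

A \emph{hyperk\"ahler triple} $(\omega_1,\omega_2,\omega_3)$ on a $4$-manifold consists of the K\"ahler forms of a hyperk\"ahler metric for complex structures $I_1,I_2,I_3$ with $I_1I_2=I_3$. Unless we say otherwise we use the complex structure $I_1$, for which $\omega_2+\I\omega_3$ is a holomorphic volume form.

\begin{definition}\label{def:GammaK3}
An action of $\Gamma$ is \emph{compatible} with a hyperk\"ahler triple if
\[
\gamma_i^*\omega_i=\omega_i,\qquad \gamma_i^*\omega_j=-\omega_j\quad(j\neq i).
\]
A \emph{$\Gamma$-K3 surface} is a K3 surface $K$ with a hyperk\"ahler triple $(\kappa_1,\kappa_2,\kappa_3)$ and a compatible action. Its \emph{rotation} $K'$ is the same manifold with the triple $(\kappa_2,\kappa_1,-\kappa_3)$, and with the actions of $\gamma_1$ and $\gamma_2$ interchanged.
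\end{definition}

The rotation is again a $\Gamma$-K3 surface. Each $\gamma_i$ is holomorphic for $I_i$ and changes the sign of the corresponding holomorphic $2$-form. Its fixed set $K^{\gamma_i}$ is therefore a smooth $I_i$-holomorphic curve, possibly empty or disconnected.

\begin{lemma}\label{lem:product}
Let $(\kappa_i)$ and $(\omega_i)$ be hyperk\"ahler triples on two $4$-manifolds with compatible actions of $\Gamma$. Then
\begin{equation}\label{eq:product}
\Phi=\tfrac12\kappa_1^2+\tfrac12\omega_1^2+\kappa_1\wedge\omega_1+\kappa_2\wedge\omega_2-\kappa_3\wedge\omega_3
\end{equation}
is a torsion-free $\Spin$-structure on the product, and it is invariant under the diagonal action. It is unchanged if the two triples are replaced by $(\kappa_2,\kappa_1,-\kappa_3)$ and $(\omega_2,\omega_1,-\omega_3)$.
\end{lemma}

\begin{proof}
The form $\Phi$ comes from the Calabi--Yau structure
\[
\varpi=\kappa_1+\omega_1,\qquad \Omega=(\kappa_2+\I\kappa_3)\wedge(\omega_2+\I\omega_3).
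\]
The other two assertions can be read off from \eqref{eq:product}, since $\kappa_1^2=\kappa_2^2$ and $\omega_1^2=\omega_2^2$.
\end{proof}

\section{The twisted gluing}\label{sec:gluing}

\subsection{A rational elliptic surface without real points}

Let $([u:v],[z_0:z_1])$ be coordinates on $\C P^1\times\C P^1$. Consider the double cover
\begin{equation}\label{eq:R}
y^2=uv\bigl(uv\,z_0^2+(u^2-v^2)z_1^2\bigr),
\end{equation}
where $y$ has bidegree $(2,1)$, and let $R$ be its minimal resolution. Put $z=z_1/z_0$. Let $E\subset R$ be the fibre $z=\infty$, and let $R^\circ=R\setminus E$. On the chart $z_0=1$ we define
\[
\gamma_1(u,v,y,z)=(u,v,y,-z),\qquad
\gamma_2(u,v,y,z)=(-\bar v,\bar u,\bar y,\bar z).
\]
Both maps preserve \eqref{eq:R}. They are commuting involutions, since $(u,v,y)$ and $(-u,-v,y)$ represent the same point. They extend over $z=\infty$ and lift to the minimal resolution. Hence $\Gamma$ acts on $R$, with $\gamma_3=\gamma_1\gamma_2$.

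\begin{lemma}\label{lem:R}
The surface $R$ has the following properties.
\begin{enumerate}
\item[(a)] The curve $E$ is smooth of genus one. There is a meromorphic $2$-form $\Theta$ on $R$ with divisor $-E$, such that $\gamma_1^*\Theta=-\Theta$ and $\gamma_2^*\Theta=\overline{\Theta}$.
\item[(b)] $R$ is rational, $\chi(R)=12$ and $\tau(R)=-8$. The surface $R^\circ$ is simply-connected.
\item[(c)] The involutions $\gamma_2$ and $\gamma_3$ have no fixed points.
\item[(d)] The fixed set of $\gamma_1$ in $R^\circ$ consists of four disjoint smooth rational curves of self-intersection $-2$. They are exchanged in pairs by $\gamma_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The branch curve consists of the lines $u=0$ and $v=0$ and a smooth curve of bidegree $(2,2)$. This curve meets each line only at $z=0$. Near $u=z=0$, with $v=1$, the equation of the cover is
\[
u^2-z^2u(1-u^2)-y^2=0 .
\]
For small $z$, the left-hand side has a nondegenerate critical point in $(u,y)$ near the origin, with critical value $-z^4/4+O(z^6)$. The Morse lemma with parameter $z^2$ turns the equation into $ab=z^4$. The point $v=z=0$ is treated in the same way. So the cover has exactly two singular points, both of type $A_3$, and the resolution is crepant.

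(a) The curve $E$ is given by $y^2=uv(u^2-v^2)$. The canonical bundle of $R$ is the pullback of $\mathcal{O}(0,-1)$, and we may take $\Theta=dz\wedge(v\,du-u\,dv)/y$.

(b) Since $H^1(\mathcal{O}(-2,-1))=0$, we have $H^1(R,\mathcal{O}_R)=0$. The plurigenera vanish by (a), so $R$ is rational by Castelnuovo's criterion. Then $K_R^2=0$ gives $\chi(R)=12$ and $\tau(R)=-8$. The group $\pi_1(R^\circ)$ is normally generated by a meridian of $E$. The ramification curve over $u=0$ gives a section of $z\colon R\to\C P^1$, and the meridian bounds a disc in this section.

(c) Both maps cover the antipodal map $[u:v]\mapsto[-\bar v:\bar u]$.

(d) Since $\gamma_1^*\Theta=-\Theta$, the differential of $\gamma_1$ has eigenvalues $1$ and $-1$ at every fixed point in $R^\circ$. All these points lie in the fibre $z=0$. By the local equation $ab=z^4$, this fibre is a cycle of eight $(-2)$-curves. It consists of the proper transforms of the curves $y=\pm uv$, joined by two chains of three exceptional curves.

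The two proper transforms are fixed pointwise, so $\gamma_1$ preserves every component. The eigenvalues show that exactly one of the two components through each node is fixed pointwise. A component which is not fixed pointwise has only two fixed points, namely its nodes. Thus the fixed set consists of the two proper transforms and the middle curve of each chain. Finally, $\gamma_2$ exchanges the curves $y=\pm uv$, and it also exchanges the two singular points.
\end{proof}

\subsection{The cylindrical end and its symmetry}

Put $w=1/z$. Then $\gamma_1^*w=-w$ and $\gamma_2^*w=\bar w$. Choose a $\Gamma$-invariant connection for the fibration $w$ near $E$. Parallel transport along rays identifies a neighbourhood of $E$ equivariantly with the product of a disc and $E$. Write $E=\C/\Lambda$, with a coordinate $\zeta$ such that the polar part of $\Theta$ is $-(dw/w)\wedge d\zeta$. By Lemma \ref{lem:R}(a),
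\[
\gamma_1(\zeta)=-\zeta+c_1,\qquad \gamma_2(\zeta)=\bar\zeta+c_2
\]
for some constants $c_1$ and $c_2$.

The lattice $\Lambda$ is invariant under conjugation. So either it has the form $\ell_2\Z\oplus\I\ell_3\Z$ with $\ell_2,\ell_3>0$, or it has a basis $\{\lambda,\bar\lambda\}$. In the second case $\gamma_2^2=1$ gives $c_2+\bar c_2\in\Z(\lambda+\bar\lambda)$. After subtracting a multiple of $\lambda$ we may assume that $c_2$ is imaginary. Then $\gamma_2$ fixes $c_2/2$, contrary to Lemma \ref{lem:R}(c). Hence the first case holds. We multiply $\Theta$ by a positive constant so that $\ell_2=2\pi$.

Write $w=\exp(-t-\I x_1)$ and $\zeta=x_2+\I x_3$. The end of $R^\circ$ becomes $(t_0,\infty)\times T$, where
\[
T=\R^3/(2\pi\Z\oplus2\pi\Z\oplus\ell_3\Z).
\]
On $\R\times T$ we have the flat hyperk\"ahler triple
\begin{equation}\label{eq:flat}
\omega_i=dt\wedge dx_i+dx_j\wedge dx_k,\qquad (i,j,k)\text{ a cyclic permutation of }(1,2,3).
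\end{equation}
The difference $\Theta-(\omega_2+\I\omega_3)$ is $O(e^{-t})$, together with all its derivatives.

The group $\Gamma$ preserves $t$ and acts affinely on $T$. The linear part of $\gamma_i$ fixes $x_i$ and changes the signs of the other two coordinates, so the action is compatible with \eqref{eq:flat}. It is also free. Indeed, $\gamma_1$ translates $x_1$ by $\pi$, and Lemma \ref{lem:R}(c) applies to $\gamma_2$ and $\gamma_3$. The quotient $T/\Gamma$ is the Hantzsche--Wendt manifold.

\begin{lemma}\label{lem:twist}
There is $x_*\in T$ such that, for every $L$, the map
\[
f_L(t,x)=\bigl(2L-t,\;(-x_2,-x_1,x_3)+x_*\bigr)
\]
of $\R\times T$ satisfies
\[
f_L\gamma_1=\gamma_2f_L,\qquad f_L\gamma_2=\gamma_1f_L,\qquad
f_L^*(\omega_1,\omega_2,\omega_3)=(\omega_2,\omega_1,-\omega_3).
\]
\end{lemma}

\begin{proof}
The map is well defined because $x_1$ and $x_2$ have the same period. The last identity follows from \eqref{eq:flat} for every $x_*$.

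Consider any free affine action of $\Gamma$ on $T$ with the linear parts described above, and fix $i$. Since $\gamma_i$ is a free involution, it translates $x_i$ by half a period. One of the other two involutions acts by $x_i\mapsto-x_i+c$, and this determines the action of the third on $x_i$. Moving the origin of $x_i$ changes $c$ arbitrarily. Hence any two such actions are conjugate by a translation.

Now conjugate the given action by $x\mapsto(-x_2,-x_1,x_3)$, and interchange the labels $1$ and $2$. The result is another such action. Comparing it with the given one yields $x_*$.
\end{proof}

\subsection{The asymptotically cylindrical pieces}

We use the following case of the existence and uniqueness theorems of \cite{HHN}.

\begin{theorem}[Haskins--Hein--Nordstr\"om \cite{HHN}, Theorems D and E]\label{thm:HHN}
Let $\overline X$ be a compact K\"ahler orbifold of complex dimension four. Let $\Omega$ be a meromorphic $4$-form with a simple pole along an orbifold divisor $\overline D$, and with no other zeros or poles. Assume that $X=\overline X\setminus\overline D$ is smooth. Assume also that the orbifold normal bundle of $\overline D$ is $(\C\times D)/\Z_2$, where $D$ is a compact connected complex manifold and $\Z_2$ acts by $(w,q)\mapsto(-w,\iota(q))$ for a holomorphic involution $\iota$.

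Then for every K\"ahler class $k$ on $\overline X$ there is a K\"ahler form $\varpi\in k|_X$ which satisfies \eqref{eq:CY} and converges exponentially, with all derivatives, to
\[
\kappa_D+b\,dt\wedge dx_1,\qquad w=\exp(-t-\I x_1).
\]
Here $b>0$ is a constant and $\kappa_D$ is the Ricci-flat K\"ahler form in $k|_D$. Among such forms, $\varpi$ is determined by its cohomology class, its volume form and its limit.
\end{theorem}

Let $K$ be a $\Gamma$-K3 surface with $K^{\gamma_1}\neq\emptyset$. The fixed set of $\gamma_1$ in $K\times R^\circ$ is a compact complex submanifold of codimension two. Let $\overline X$ be the quotient by $\gamma_1$ of the blow-up of $K\times R$ along this submanifold. Let $\overline D$ be the image of $K\times E$. Then $X=\overline X\setminus\overline D$ is the crepant resolution of $(K\times R^\circ)/\gen{\gamma_1}$.

The map $\gamma_2$ induces an antiholomorphic involution of $\overline X$. This involution is free by Lemma \ref{lem:R}(c). We set
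\[
Z(K)=X/\gen{\gamma_2},\qquad N=(K\times T)/\Gamma .
\]
Thus $Z(K)$ is a smooth $8$-manifold with a single end $(t_0,\infty)\times N$. Let $\Phi_{\cyl}$ be the form on this end given by \eqref{eq:product} and \eqref{eq:flat}.

\begin{proposition}\label{prop:piece}
The manifold $Z(K)$ has a torsion-free $\Spin$-structure $\Phi$ such that $\Phi-\Phi_{\cyl}$ decays exponentially with all derivatives. Its fundamental group is $\Gamma/\gen{\gamma_1}$. The map $\pi_1(N)\to\pi_1(Z(K))$ is the composite $\pi_1(N)\to\Gamma\to\Gamma/\gen{\gamma_1}$.
\end{proposition}

\begin{proof}
The form $(\kappa_2+\I\kappa_3)\wedge\Theta$ is $\gamma_1$-invariant. Since the resolution is crepant, it defines a form $\Omega$ on $\overline X$ as in Theorem \ref{thm:HHN}, and $\gamma_2^*\Omega=\overline\Omega$. The hypothesis on the normal bundle holds with $D=K\times E$ and $\iota=\gamma_1$, because $\gamma_1^*w=-w$.

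Next we choose a K\"ahler class. By averaging and scaling, we find a K\"ahler form $\eta$ on $R$ with
\[
\gamma_1^*\eta=\eta,\qquad \gamma_2^*\eta=-\eta,\qquad \int_E\eta=2\pi\ell_3 .
\]
The $\gamma_1$-invariant parts of $H^2(K,\R)$ and $H^2(R,\R)$ are defined over $\Q$ and are of type $(1,1)$. Therefore $[\kappa_1+\eta]$ is a positive combination of invariant ample classes. It descends to an ample real class $h$ on the projective variety $(K\times R)/\gen{\gamma_1}$.

Let $e$ be the class of the exceptional divisor in $\overline X$. As $-e$ is relatively ample, $k=h-\delta e$ is ample for small $\delta>0$, and so it is an orbifold K\"ahler class. It satisfies $\gamma_2^*k=-k$. The exceptional divisor is disjoint from $\overline D$, so the Ricci-flat form in $k|_D$ is $\kappa_1+dx_2\wedge dx_3$.

Let $\varpi$ be given by Theorem \ref{thm:HHN}. Letting $t\to\infty$ in \eqref{eq:CY} shows that $b=1$. Hence $\varpi$ converges to $\kappa_1+\omega_1$. The K\"ahler form $-\gamma_2^*\varpi$ has the same class, volume form and limit as $\varpi$, so the two are equal. Consequently $\frac12\varpi^2+\operatorname{Re}\Omega$ descends to $Z(K)$, and it has the required limit.

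The blow-up of $K\times R^\circ$ is simply-connected by Lemma \ref{lem:R}(b). The involution $\gamma_1$ has fixed points on it, so the quotient $X$ is simply-connected as well. Thus $X$ is the universal cover of $Z(K)$. Over $N$ this cover is $(K\times T)/\gen{\gamma_1}$, which proves the last two assertions.
\end{proof}

\subsection{Gluing the two pieces}

From now on we assume that $K^{\gamma_1}$ and $K^{\gamma_2}$ are both nonempty. Then Proposition \ref{prop:piece} applies both to $K$ and to its rotation $K'$.

For large $L$, remove the sets $\{t\geqslant L+1\}$ from $Z(K)$ and $Z(K')$. By Lemma \ref{lem:twist}, the map $\mathrm{id}_K\times f_L$ descends to a diffeomorphism between the two collars $\{L-1<t<L+1\}$. By Lemma \ref{lem:product}, this diffeomorphism identifies the two forms $\Phi_{\cyl}$. Gluing along it gives a compact oriented $8$-manifold $M(K)$, whose diffeomorphism type does not depend on $L$.

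\begin{proposition}\label{prop:torsionfree}
The manifold $M(K)$ has a torsion-free $\Spin$-structure.
\end{proposition}

\begin{proof}
We argue as in \cite{DY}. On the end of either piece, $\Phi-\Phi_{\cyl}$ is closed and decays exponentially. Hence it equals $d\Xi$, where
\[
\Xi=-\int_t^\infty\iota_{\partial_t}(\Phi-\Phi_{\cyl})\,ds .
\]
For some $\beta>0$, the form $\Xi$ and its derivatives are $O(e^{-\beta t})$.

Fix a smooth function $\rho$ which equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. On each end, replace $\Phi$ by $\Phi_{\cyl}+d(\rho(t-L)\Xi)$. The resulting forms agree on the collar, and so define a closed $4$-form $\widetilde\Phi_L$ on $M(K)$. It is a Cayley form outside the two bands $\{L-2\leqslant t\leqslant L-1\}$. On these bands it differs from $\Phi_{\cyl}$ by $O(e^{-\beta L})$ in every $C^j$ norm.

For large $L$ we may therefore put $\Phi_L=\Pi(\widetilde\Phi_L)$ and $\phi_L=\widetilde\Phi_L-\Phi_L$. Then $d\Phi_L+d\phi_L=0$. The form $\phi_L$ is supported in the two bands, so
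\[
\|\phi_L\|_{L^2}+\|d\phi_L\|_{L^{10}}=O(e^{-\beta L}).
\]
The curvature of $g_{\Phi_L}$ is bounded, and its injectivity radius is bounded below, independently of $L$.

Take $\lambda=\mu=\nu=1$ in Theorem \ref{thm:exist}. Fix $\epsilon<\epsilon_*$ so small that the conditions on the curvature and the injectivity radius hold for all large $L$. The conditions on $\phi_L$ then hold once $L$ is large enough.
\end{proof}

\subsection{The topology of the glued manifold}

\begin{proposition}\label{prop:pi1}
The manifold $M(K)$ is simply-connected.
\end{proposition}

\begin{proof}
The map $\pi_1(N)\to\Gamma$ is onto, since $K\times T$ is connected. Label the elements of $\Gamma$ as on the first piece. By Proposition \ref{prop:piece}, the fundamental groups of the two pieces are the quotients $\Gamma/\gen{\gamma_1}$ and $\Gamma/\gen{\gamma_2}$ of $\pi_1(N)$. Van Kampen's theorem gives $\pi_1(M(K))=\Gamma/\gen{\gamma_1,\gamma_2}=1$.
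\end{proof}

Let $C$ be the abstract disjoint union of the curves $K^{\gamma_1}$ and $K^{\gamma_2}$. Let $c$ be the number of its components and $g$ the sum of their genera, so that $\chi(C)=2c-2g$. Let $n_0$ be the multiplicity of the trivial character of $\Gamma$ in $H^2(K,\R)$. For $i=1,2,3$, let $n_i$ be the multiplicity of the character with kernel $\gen{\gamma_i}$.

\begin{proposition}\label{prop:invariants}
The manifold $M=M(K)$ satisfies
\begin{equation}\label{eq:tauchi}
\tau(M)=64+2\chi(C),\qquad \chi(M)=144+6\chi(C).
\end{equation}
Its Betti numbers are
\begin{equation}\label{eq:betti}
b^2=8+n_0+2c,\qquad b^3=4g,\qquad b^4=2+8n_0+6n_1+6n_2+2n_3+4c .
\end{equation}
\end{proposition}

\begin{proof}
Glue two truncated copies of $R^\circ$ by $f_L$, and call the result $S$. By Lemma \ref{lem:R}(b) and Novikov additivity, $S$ is a closed simply-connected oriented $4$-manifold with $\chi(S)=24$ and $\tau(S)=-16$. The group $\Gamma$ acts on $S$, with $\gamma_1$ and $\gamma_2$ interchanged on the second copy. By Lemma \ref{lem:R}, $\gamma_1$ fixes four $(-2)$-spheres in the first copy, $\gamma_2$ fixes four in the second, and $\gamma_3$ acts freely.

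Put $O=(K\times S)/\Gamma$. Since the fixed spheres are exchanged in pairs, the singular set $F$ of $O$ consists of two copies of $C\times S^2$. Near each component of $F$, the space $O$ is a complex orbifold with transverse singularity $\C^2/\{\pm1\}$. By construction, $M$ is obtained by blowing up $F$.

The space $O$ is a rational homology manifold, and the exceptional set is a $\C P^1$-bundle over $F$. The Mayer--Vietoris sequence therefore gives
\begin{equation}\label{eq:blowup}
H^j(M,\R)=H^j(O,\R)\oplus H^{j-2}(F,\R).
\end{equation}
A class in the second summand is pulled back to the exceptional set and then pushed forward to $M$. For $j=4$ the two summands are orthogonal, by the projection formula. The normal bundle of the exceptional set has degree $-2$ on each fibre, so the intersection form on the second summand is $-2$ times that of $F$. A product of two surfaces has signature zero. Hence
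\[
\tau(M)=\tau(O),\qquad \chi(M)=\chi(O)+\chi(F)=\chi(O)+4\chi(C).
\]

We compute the invariants of $O$ by averaging over $\Gamma$. The Lefschetz formula gives
\[
\chi(O)=\frac14\sum_{\gamma\in\Gamma}\chi(K^\gamma)\,\chi(S^\gamma)=\frac14\bigl(24^2+8\chi(C)\bigr)=144+2\chi(C).
\]
By the $G$-signature theorem \cite{AS}, the equivariant signature of an orientation-preserving involution of a closed $4$-manifold is the self-intersection number of its fixed surface. On $S$ this number is $-8$ for $\gamma_1$ and $\gamma_2$, and $0$ for $\gamma_3$. On $K$ it is $-\chi(K^{\gamma_i})$, by the adjunction formula. Equivariant signatures are multiplicative, so
\[
\tau(O)=\frac14\sum_{\gamma\in\Gamma}\tau(\gamma,K)\,\tau(\gamma,S)=\frac14\bigl(16^2+8\chi(C)\bigr)=64+2\chi(C).
\]
This proves \eqref{eq:tauchi}.

By the Lefschetz formula, the traces of $1,\gamma_1,\gamma_2,\gamma_3$ on $H^2(S,\R)$ are $22,6,6,-2$. So the four characters, in the order used for the $n_i$, have multiplicities $8,6,6,2$ in $H^2(S,\R)$. Taking invariants in the K\"unneth formula, we get
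\[
b^2(O)=8+n_0,\qquad b^3(O)=0,\qquad b^4(O)=2+8n_0+6n_1+6n_2+2n_3 .
\]
Since $(b^0,b^1,b^2)(F)=(2c,4g,4c)$, the formulas \eqref{eq:betti} follow from \eqref{eq:blowup}.
\end{proof}

\subsection{The gluing theorem}

\begin{theorem}\label{thm:gluing}
Let $K$ be a $\Gamma$-K3 surface on which $\gamma_1$ and $\gamma_2$ both have fixed points. Then $M(K)$ is a compact simply-connected $8$-manifold which admits a metric with holonomy $\Spin$. Its signature, Euler characteristic and Betti numbers are given by \eqref{eq:tauchi} and \eqref{eq:betti}.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:torsionfree} and \ref{prop:pi1}, $M(K)$ is simply-connected and has a torsion-free $\Spin$-structure. From \eqref{eq:tauchi} we obtain $3\tau-\chi=48$. Theorem \ref{thm:Ahat} now gives $\Ahat=1$, and shows that the holonomy group is $\Spin$.
\end{proof}

\section{Examples of non-positive signature}\label{sec:examples}

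By \eqref{eq:tauchi}, the signature of $M(K)$ vanishes exactly when $\chi(C)=-32$. We obtain this value from a double plane.

\subsection{Real sextics}

\begin{lemma}\label{lem:sextic}
For each $p=1,\dots,10$ there is a real ternary sextic form $s$ which defines a smooth curve in $\C P^2$, and for which $\{s\leqslant0\}\subset\R P^2$ consists of $p$ disjoint closed discs.
\end{lemma}

\begin{proof}
Suppose first that $p\leqslant9$. In affine coordinates put
\[
s_0=(x^3-x)^2+(y^3-y)^2 .
\]
The associated form is positive on $\R P^2$, except for nondegenerate zeros at the nine points of $\{-1,0,1\}^2$. By interpolation, there is a real polynomial $q$ of degree at most two in each variable which equals $-1$ at $p$ of these points and $1$ at the others. For small $\delta>0$, the set $\{s_0+\delta q\leqslant0\}$ consists of one disc around each of the $p$ chosen points, and the real zeros are regular. A small generic real perturbation makes the complex curve smooth and keeps this description.

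For $p=10$ we use the classification of smooth real plane sextics, in which the arrangement of ten ovals lying outside one another occurs \cite{Gu}.
\end{proof}

\subsection{The double planes}

Let $K_p$ be the K3 surface $\xi^2=s$ in $\C P^3(1,1,1,3)$. Let $\gamma_1$ be the covering involution $\xi\mapsto-\xi$, and let $\gamma_2$ be complex conjugation.

By Yau's theorem, the pullback of the class of a line contains a unique Ricci-flat K\"ahler form $\kappa_1$. Uniqueness gives $\gamma_1^*\kappa_1=\kappa_1$ and $\gamma_2^*\kappa_1=-\kappa_1$. Let $\kappa_2+\I\kappa_3$ be the positive multiple of $dx\wedge dy/\xi$ for which $\kappa_2^2=\kappa_1^2$. The involution $\gamma_1$ changes the sign of this form, and $\gamma_2$ conjugates it. Hence $K_p$ is a $\Gamma$-K3 surface.

\begin{lemma}\label{lem:fixed}
The curve $K_p^{\gamma_1}$ is connected of genus $10$, the curve $K_p^{\gamma_2}$ is connected of genus $p$, and $K_p^{\gamma_3}$ consists of $p$ spheres. Moreover,
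\[
(n_0,n_1,n_2,n_3)=(0,\;1,\;11-p,\;10+p).
\]
\end{lemma}

\begin{proof}
The first curve is the sextic itself. The second maps onto the region $\{s\geqslant0\}\subset\R P^2$, two-to-one over the interior and one-to-one over the boundary. This region is connected, has nonempty boundary, and has Euler characteristic $1-p$. So $K_p^{\gamma_2}$ is connected, with Euler characteristic $2-2p$. It is orientable because it is a complex curve for $I_2$. In the same way, $K_p^{\gamma_3}$ is the double of $\{s\leqslant0\}$.

By the Lefschetz formula, the traces of $1,\gamma_1,\gamma_2,\gamma_3$ on $H^2(K_p,\R)$ are
\[
22,\qquad -20,\qquad -2p,\qquad 2p-2 .
\]
The multiplicities follow from the orthogonality of characters.
\end{proof}

\subsection{The resulting manifolds}

\begin{theorem}\label{thm:examples}
For $p=1,\dots,10$, the manifold $M_p=M(K_p)$ admits a metric with holonomy $\Spin$, and
\[
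(b^2,b^3,b^4)=(12,\;40+4p,\;102-4p),\qquad \tau=32-4p,\qquad \chi=48-12p .
\]
In particular:
\begin{enumerate}
\item[(i)] $M_8$ is a simply-connected Ricci-flat representative of the Bott class;
\item[(ii)] $M_9$ and $M_{10}$ have negative signature;
\item[(iii)] $\chi(M_4)=0$, and $\chi(M_p)<0$ for $p\geqslant5$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:fixed}, Theorem \ref{thm:gluing} applies with $c=2$, $g=10+p$ and $\chi(C)=-16-2p$. Substituting these values and the $n_i$ in \eqref{eq:tauchi} and \eqref{eq:betti} gives the stated invariants. For $p=8$ we have $(\Ahat,\tau)=(1,0)$, and a metric with holonomy $\Spin$ is Ricci-flat.
\end{proof}

\section{Further examples}\label{sec:other}

Replacing $s$ by $-s$ interchanges the two real structures $\gamma_2$ and $\gamma_3$ of the double plane. Call the resulting $\Gamma$-K3 surface $K_p^-$, and put $M_p^-=M(K_p^-)$. Now $C$ consists of a curve of genus $10$ and $p$ spheres, and
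\[
(n_0,n_1,n_2,n_3)=(0,\;1,\;10+p,\;11-p).
\]
Theorem \ref{thm:gluing} shows that $M_p^-$ is a compact $\Spin$-manifold, with the invariants in the last row of Table \ref{tab}.

\begin{table}[ht]
\caption{Invariants of the $\Spin$-manifolds $M_p$ and $M_p^-$, $1\leqslant p\leqslant10$}\label{tab}
\begin{tabular}{cccccc}
\toprule
 & $b^2$ & $b^3$ & $b^4$ & $\tau$ & $\chi$\\
\midrule
$M_4$ & $12$ & $56$ & $86$ & $16$ & $0$\\
$M_8$ & $12$ & $72$ & $70$ & $0$ & $-48$\\
$M_9$ & $12$ & $76$ & $66$ & $-4$ & $-60$\\
$M_{10}$ & $12$ & $80$ & $62$ & $-8$ & $-72$\\
\midrule
$M_p$ & $12$ & $40+4p$ & $102-4p$ & $32-4p$ & $48-12p$\\
$M_p^-$ & $10+2p$ & $40$ & $94+8p$ & $28+4p$ & $36+12p$\\
\bottomrule
\end{tabular}
\end{table}

Together, the two families realize every multiple of four from $-8$ to $68$ as the signature of a compact $\Spin$-manifold. We do not know whether the signatures of compact $\Spin$-manifolds are bounded below.

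\begin{thebibliography}{99}

\bibitem{AS} M. F. Atiyah and I. M. Singer, \emph{The index of elliptic operators III}, Ann. of Math. \textbf{87} (1968), 546--604.

\bibitem{Ba} Y. Bazaikin, \emph{The topology of a compact nonformal manifold with holonomy $\Spin$}, arXiv:2611.29751.

\bibitem{Bo} C. Borcea, \emph{K3 surfaces with involution and mirror pairs of Calabi--Yau manifolds}, in Mirror Symmetry II, Amer. Math. Soc., 1997, 717--743.

\bibitem{BS} A. P. Braun and S. Sch\"afer-Nameki, \emph{$\Spin$-manifolds as generalized connected sums and 3d $\mathcal N=1$ theories}, J. High Energy Phys. (2018), no. 6, 103.

\bibitem{Cl} R. Clancy, \emph{New examples of compact manifolds with holonomy $\Spin$}, Ann. Global Anal. Geom. \textbf{40} (2011), 203--222.

\bibitem{DY} M. Doi and N. Yotsutani, \emph{Gluing construction of compact $\Spin$-manifolds}, J. Math. Soc. Japan \textbf{71} (2019), 349--382.

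\bibitem{Fu} A. Futaki, \emph{Scalar-flat closed manifolds not admitting positive scalar curvature metrics}, Invent. Math. \textbf{112} (1993), 23--29.

\bibitem{Gu} D. A. Gudkov, \emph{The topology of real projective algebraic varieties}, Russian Math. Surveys \textbf{29} (1974), no. 4, 1--79.

\bibitem{HHN} M. Haskins, H.-J. Hein and J. Nordstr\"om, \emph{Asymptotically cylindrical Calabi--Yau manifolds}, J. Differential Geom. \textbf{101} (2015), 213--265.

\bibitem{J96} D. D. Joyce, \emph{Compact $8$-manifolds with holonomy $\Spin$}, Invent. Math. \textbf{123} (1996), 507--552.

\bibitem{J99} D. D. Joyce, \emph{A new construction of compact $8$-manifolds with holonomy $\Spin$}, J. Differential Geom. \textbf{53} (1999), 89--130.

\bibitem{J00} D. D. Joyce, \emph{Compact Manifolds with Special Holonomy}, Oxford University Press, 2000.

\bibitem{JK} D. D. Joyce and S. Karigiannis, \emph{A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi--Hanson spaces}, J. Differential Geom. \textbf{117} (2021), 255--343.

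\bibitem{KLRY} A. Klemm, B. Lian, S.-S. Roan and S.-T. Yau, \emph{Calabi--Yau four-folds for M- and F-theory compactifications}, Nuclear Phys. B \textbf{518} (1998), 515--574.

\bibitem{K03} A. Kovalev, \emph{Twisted connected sums and special Riemannian holonomy}, J. Reine Angew. Math. \textbf{565} (2003), 125--160.

\bibitem{K13} A. Kovalev, \emph{Asymptotically cylindrical manifolds with holonomy $\Spin$. I}, arXiv:1309.5027.

\bibitem{Mi} J. Milnor, \emph{Spin structures on manifolds}, Enseign. Math. \textbf{9} (1963), 198--203.

\bibitem{SVW} S. Sethi, C. Vafa and E. Witten, \emph{Constraints on low-dimensional string compactifications}, Nuclear Phys. B \textbf{480} (1996), 213--224.

\bibitem{Vo} C. Voisin, \emph{Miroirs et involutions sur les surfaces K3}, Ast\'erisque \textbf{218} (1993), 273--323.

\end{thebibliography}
\end{document}
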